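# Eulerian Data Assimilation with a Single Sensor: Identifiability, Stability, and MAP Estimators Under Mesh Refinement

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that one scalar time series determines a two-dimensional Navier–Stokes flow, at any viscosity, provided that the known forcing is generic in time. The sensor may be any nonzero linear functional, such as one velocity component at one point, and genericity is needed in only four Fourier modes of the forcing. For an open and dense set of smooth time-periodic forcings, finitely many readings per period determine the flow exponentially fast. For random forcing with Matérn spatial covariance, we prove a Hölder stability estimate. As consequences, discretized posteriors and MAP estimators based on a single sensor converge to the true flow as the mesh is refined and data accumulate, and a cycled MAP estimator tracks the flow uniformly in time.

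## 1. Introduction

Weather forecasting, oceanography, and flow control all require reconstructing a velocity field from instruments that stay in one place. The model problem, known as Eulerian data assimilation, asks for the initial condition of the two-dimensional Navier–Stokes equations given noisy readings at finitely many fixed points. Its Bayesian formulation is due to Cotter, Dashti, Robinson, and Stuart [6]. Sanz-Alonso and Waniorek [25] proved that, for fixed data, cluster points of the discretized *maximum a posteriori* (MAP) estimators are MAP estimators of the continuum problem. These results leave open whether the continuum problem recovers the true flow, and how many sensors this takes. We show that one is enough when the forcing is generic.

Existing guarantees require many sensors. The posterior consistency theorem of Nickl and Titi [21] uses measurement locations that fill the domain. Foias and Temam [9] showed that finitely many nodes determine the long-time behavior, and the bound of Jones and Titi [15] on their number grows linearly with the Grashof number. Accuracy results for nudging [2] and for the filtering distribution [24] likewise require a resolution that increases as the viscosity decreases. Nodal parametrizations of the attractor [10, 17] use a number of points proportional to its dimension. The delay embedding theorem in [23] applies on the attractor and to a prevalent observable, not to a prescribed sensor. Two nodes suffice for the one-dimensional Ginzburg–Landau equation [16], and four for the Kuramoto–Sivashinsky equation [8]. To our knowledge, no count independent of the viscosity was available for generically forced Navier–Stokes flows.

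The theme of this paper is that the nonlinearity, stirred by a time-dependent forcing, carries information from every scale to any sensor. Our main algebraic result is that the symmetrized Euler nonlinearity has no nonzero ideal on which a sensor vanishes. It leads to a nonlinear counterpart of detectability, the property that underlies long-time guarantees for linear ensemble Kalman filters [4, 14].

Several ingredients are borrowed. Testing observability by Lie derivatives goes back to Hermann and Krener [13], and Sussmann [26] proved that generic inputs distinguish the states of observable finite-dimensional analytic systems. Mattingly and Pardoux [20] and Kuksin, Nersesyan, and Shirikyan [18] used the time irregularity of the forcing to separate terms in an identity. These are the closest works in method. They treat the adjoint linearized equation observed on the forced modes, whereas we treat pairs of nonlinear solutions and a sensor unrelated to the forcing. The generation of all modes from four is known [1, 11], and Lemma A.1 is a pathwise Norris-type lemma in the spirit of [12].

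Our results have two main limitations. They allow arbitrarily small periodic modulations of any smooth steady forcing, but not the steady forcing itself. In addition, the constants are not explicit and depend on the viscosity.

### 1.1. Outline and Main Contributions

- Section 2 formulates the inverse problem and its discretization.
- Section 3 proves that any single sensor identifies the initial condition, under an explicit condition on four modes of the forcing (Theorem 3.4) and for generic smooth periodic forcing (Theorem 3.5).
- Section 4 establishes stability. Theorem 4.1 shows that one node is determining for an open and dense set of periodic forcings. Theorem 4.3 gives Hölder stability under random forcing.
- Section 5 proves convergence of discretized posteriors and MAP estimators to the truth (Theorem 5.1) and time-uniform accuracy (Theorem 5.2).
- Section 6 lists open problems.

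### 1.2. Notation

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, and let $H$ be the space of real, mean-zero, divergence-free $L^2$ vector fields, with norm $\|\cdot\|$. The Stokes operator $A=-\Delta$ has orthonormal eigenfunctions $\varphi_j$ and eigenvalues $1=\lambda_1\le\lambda_2\le\cdots$, with $\lambda_j\asymp j$. The space $H^s$ has norm $\|u\|_s=\|A^{s/2}u\|$, and $H^\infty=\bigcap_sH^s$. We set $\mathcal K_R=\{u:\|u\|_1\le R\}$ and $k^\perp=(-k_2,k_1)$. Time intervals have nonempty interior. Positive constants $c,C$ may change from line to line.

## 2. Problem Setting and Computational Framework

Subsection 2.1 introduces the inverse problem. Subsection 2.2 describes its discretization and collects standard estimates.

### 2.1. Inverse Problem

Fix any viscosity $\nu>0$, and let $B(a,b)$ be the Leray projection of $a\cdot\nabla b$. For a known forcing $f$, we write $v(t;u)$ for the solution of

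$$\dot v+\nu Av+B(v,v)=f,\qquad v(0)=u\in H.\tag{2.1}$$

A *sensor* is a nonzero continuous linear functional $\ell$ on some $H^s$. We wish to recover $u$ from the scalar signal $t\mapsto\ell(v(t;u))$.

**Example 2.1 (Sensors).** A *point sensor* is $\ell(v)=\mathbf d\cdot v(x_0)$, with $x_0\in\mathbb T^2$ and $\mathbf d$ a unit vector. It is continuous on $H^2$. Other examples are one real Fourier coefficient, a local average of one velocity component, and the vorticity at a point.

**Example 2.2 (Failure Without Forcing).** Let $f=0$. The multiplicities of the eigenvalues of $A$ are unbounded, so any finite family of sensors vanishes on some eigenfunction $\varphi$, with eigenvalue $\lambda$ say. Since $B(\varphi,\varphi)=0$, the solution $e^{-\nu\lambda t}\varphi$ produces the same data as the zero solution. Some hypothesis on the forcing is therefore necessary.

Define the commutative product $a\star b=B(a,b)+B(b,a)$. It satisfies $\|a\star b\|_s\le C\|a\|_{s+1}\|b\|_{s+1}$ for $s\ge1$. The difference of two solutions $v_1,v_2$ of (2.1) solves

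$$\dot w+\nu Aw+z\star w=0,\qquad z=\tfrac12(v_1+v_2).\tag{2.2}$$

A *triple* on an interval $I$ is $(v_1,v_2,w)\in C^1(I;H^\infty)^3$, where $v_1,v_2$ solve the equation in (2.1) and $w$ is any solution of (2.2). We do not require $w=v_1-v_2$, so that limits of normalized differences are included.

### 2.2. Computational Framework

As in [25], let $P_n$ be the orthogonal projection onto $\mathcal V_n=\operatorname{span}\{\varphi_1,\dots,\varphi_n\}$. The Galerkin solution $v^n(t;u)$ solves

$$\dot v^n+\nu Av^n+P_nB(v^n,v^n)=P_nf,\qquad v^n(0)=P_nu.$$

**Proposition 2.3 (Standard Estimates).** *Let $s\ge2$ be an integer, $f\in C([0,T];H^s)$, and $0<\delta<T$. The following hold with constants depending only on $\nu,s,\delta,T,R$ and a bound on $f$ in this space.*

1. *For $j=0,1$, we have $\|v(t)\|_j\le e^{-\nu t}\|u\|_j+(1-e^{-\nu t})\nu^{-1}\sup\|f\|_j$. The same holds for $v^n$.*
2. *If $\|u\|\le R$, then $\|v\|_s+\|\dot v\|_{s-2}\le C$ on $[\delta,T]$, and likewise for $v^n$. If $v_1,v_2$ are two such solutions and $w$ solves (2.2), then $\|w\|\le C\|w(0)\|$ on $[0,T]$ and $\|w\|_s+\|\dot w\|_{s-2}\le C\|w(0)\|$ on $[\delta,T]$.*
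3. *If $u\in\mathcal K_R$, then $\|v-v^n\|_{s/2}\le Cn^{-1/4}$ on $[\delta,T]$.*
4. *If $u_1\ne u_2$ belong to $\mathcal K_R$, then $\|v(t;u_1)-v(t;u_2)\|\ge\exp(-C\|u_1-u_2\|^{-2})$ on $[0,T]$.*

*Proof.* Parts 1 and 2 are the classical energy, enstrophy, and smoothing estimates [5, 27]. For data in $\mathcal K_R$, the enstrophy estimate also bounds $\int_0^T(\|v\|_2^2+\|v^n\|_2^2)\,dt$.

For part 3, put $e=P_nv-v^n$ and $q=v-P_nv$, so that $\|q\|^2\le C/n$. Ladyzhenskaya's inequality gives

$$\tfrac{d}{dt}\|e\|^2\le C\|v\|_1^2\|e\|^2+C(\|v\|_2^2+\|v^n\|_2^2)\|q\|^2 .$$

Hence $\|v-v^n\|\le Cn^{-1/2}$, and we interpolate with part 2.

Part 4 is the Dirichlet quotient argument of [3, 21]. Let $w$ be the difference and $Q=\|w\|_1^2/\|w\|^2$. Since $\|z\star w\|\le C\|z\|_2\|w\|_1$, we have

$$\dot Q\le C\|z\|_2^2\,Q,\qquad \tfrac d{dt}\log\|w\|\ge-C(Q+\|z\|_2^2).$$

Integrate and use $Q(0)\le4R^2\|w(0)\|^{-2}$. ∎

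Part 2 and the Arzelà–Ascoli theorem give the following compactness property.

**Lemma 2.4 (Compactness of Triples).** *Let $f_j\to f$ in $C([t_0,t_1];H^\infty)$. Any sequence of triples for $f_j$ on $(t_0,t_1]$ that is uniformly bounded in $H^3$ or, more generally, in $H\times H\times H$ has a subsequence converging to a triple for $f$, locally uniformly on $(t_0,t_1]$ in every $H^s$.*

## 3. Identifiability from a Single Sensor

This section states the identifiability theorems. Subsection 3.1 develops the algebra behind them, and Subsections 3.2 and 3.3 contain their proofs.

For $k\in\mathbb Z^2\setminus\{0\}$, let $\psi_k=-ik^\perp|k|^{-2}e^{ik\cdot x}$ be the velocity field with vorticity $e^{ik\cdot x}$, and set $\psi_0=0$. Let $g_1,\dots,g_4$ be the real and imaginary parts of $\psi_{(1,0)}$ and $\psi_{(1,1)}$. For $\xi\in\mathbb R^4$, write $\xi\cdot g=\sum_i\xi_ig_i$.

**Definition 3.1.** A forcing $f\in C(I_0;H^\infty)$ is *identifying* if the following holds for every sensor $\ell$ and every triple on an interval $I\subset I_0$: if $\ell(w)=0$ on $I$, then $w=0$ on $I$.

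**Definition 3.2.** A function $\xi\in C^r(I_0;\mathbb R^4)$, with $r\ge0$ an integer, is *exciting* if for each $i$ there is a dense set of times at which $b\cdot\xi^{(r)}$ fails to be differentiable for every $b\in\mathbb R^4$ with $b_i\ne0$.

**Example 3.3 (Exciting Amplitudes).**

(a) Choose distinct points $t_{ij}\in[0,T)$ such that $\{t_{ij}\}_{j\ge1}$ is dense for each $i$. The function $\sum_j2^{-j}|\sin(\pi(t-t_{ij})/T)|$ has a corner at each $t_{ij}$ and is differentiable elsewhere in $[0,T)$. Subtracting its mean and taking $r$ successive mean-zero primitives defines the components of a $T$-periodic exciting function of class $C^r$. Nonzero multiples and smooth perturbations of it remain exciting.

(b) Let $W$ be a Brownian motion in $\mathbb R^4$. Its normalized increments over $[t+2^{-j-1},t+2^{-j}]$ are independent standard Gaussians, so they are almost surely dense in $\mathbb R^4$. Hence, almost surely,

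$$b\cdot(W(t')-W(t))\ne o(|t'-t|^{1/2})\quad\text{as }t'\to t,\quad\text{for all rational }t\text{ and all }b\ne0.\tag{3.1}$$

Brownian motion, the Ornstein–Uhlenbeck process, and their iterated primitives are therefore almost surely exciting.

**Theorem 3.4 (Identifiability).** *Let $f_0\in C^\infty(I_0;H^\infty)$ and let $\xi$ be exciting. Then $f_0+\xi\cdot g$ is identifying. Moreover, for any identifying forcing on $[0,T]$, any sensor $\ell$, and any interval $I\subset(0,T]$, the map $u\mapsto\ell(v(\cdot\,;u))|_I$ is injective on $H$.*

Roughness of the forcing is only a tool. Fix $T>0$, and let $\mathbb F$ be the Fréchet space of $T$-periodic forcings in $C^\infty(\mathbb R;H^\infty)$.

**Theorem 3.5 (Generic Smooth Forcing).** *The identifying forcings form a dense $G_\delta$ subset of $\mathbb F$. More precisely, for every $f_0\in\mathbb F$, the forcing $f_0+\xi\cdot g$ is identifying for all $\xi$ in a dense $G_\delta$ subset of $C^\infty(\mathbb R/T\mathbb Z;\mathbb R^4)$.*

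### 3.1. Algebraic Structure of the Nonlinearity

We extend $\star$ and all sensors complex-linearly. The identity $\operatorname{curl}(a\star b)=a\cdot\nabla\operatorname{curl}b+b\cdot\nabla\operatorname{curl}a$ gives

$$\psi_k\star\psi_l=c(k,l)\,\psi_{k+l},\qquad c(k,l)=(k^\perp\cdot l)\big(|k|^{-2}-|l|^{-2}\big),\tag{3.2}$$

with $c(k,l)=0$ if $k$ or $l$ is zero. Let $\mathcal T\subset H^\infty$ denote the trigonometric polynomials.

**Lemma 3.6 (Four Modes Generate).** *A subspace of $H^\infty$ that contains $g_1,\dots,g_4$ and is closed under $\star$ contains $\mathcal T$.*

*Proof.* Consider the set of $k$ such that $\psi_k$ lies in the complexified subspace. It is symmetric. By (3.2), it contains the sum of any two of its elements that are not parallel and have different lengths. We obtain successively

$$(0,1)=(1,1)-(1,0),\quad(2,1)=(1,1)+(1,0),\quad(2,0)=(2,1)-(0,1),\quad(1,-1)=(2,0)-(1,1).$$

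A unit coordinate vector may be added to any element with two nonzero coordinates. Starting from $(\pm1,\pm1)$, we thus reach the four open quadrants and then the axes. ∎

The next lemma shows that two high-frequency multiplications act, in the limit, as a differential operator on the vorticity. For $m\in\mathbb Z^2\setminus\{0\}$, set $T_m=(m\cdot\nabla)(m^\perp\cdot\nabla)$.

**Lemma 3.7 (High-Frequency Limit).** *For $k\neq0$, $p\in\mathbb Z^2$, and $L\in\mathbb N$,*

$$L\operatorname{curl}\big(\psi_{p-Lm}\star(\psi_{Lm}\star\psi_k)\big)=2i|m|^{-4}\,T_m\big(e^{ip\cdot x}\,m\cdot\psi_k\big)+\varrho\,e^{i(k+p)\cdot x},$$

*where the scalar $\varrho$ satisfies $|\varrho|\le C_m(|k|+|p|)^4/L$.*

*Proof.* Put $q=k+p$ and $\mu=|k|+|p|$. The left side equals $L\,c(k,Lm)\,c(k+Lm,p-Lm)\,e^{iq\cdot x}$. The first term on the right equals

$$-2|m|^{-4}\,\frac{k^\perp\cdot m}{|k|^2}\,(m^\perp\cdot q)(m\cdot q)\,e^{iq\cdot x}.$$

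If $\mu\le L/2$, then $L^{-1}c(k,Lm)=(k^\perp\cdot m)|k|^{-2}+O(\mu/L^2)$, and

$$\begin{aligned}L^2c(k+Lm,p-Lm)&=L^2\,\frac{(L\,m^\perp\cdot q+k^\perp\cdot q)(-2L\,m\cdot q+|p|^2-|k|^2)}{|k+Lm|^2\,|p-Lm|^2}\\&=-2|m|^{-4}(m^\perp\cdot q)(m\cdot q)+O(\mu^3/L).\end{aligned}$$

Multiplying these gives the claim. If $\mu>L/2$, the bound $|c(k,l)|\le\max\{|k|,|l|\}$ shows that both terms are $O(\mu^3)$, hence $O(\mu^4/L)$. ∎

Every sensor has the form $\ell(w)=\langle\Psi,\operatorname{curl}w\rangle$ for a unique nonzero mean-zero distribution $\Psi$. For a point sensor, $\Psi(x)=\mathbf d\cdot\nabla^\perp G(x_0-x)$, where $G$ is the Green function of the Laplacian on $\mathbb T^2$. The function $G$ is real-analytic away from the origin, and $G-\frac1{2\pi}\log|x|$ is real-analytic near it. Identify $x-x_0$ with a complex number $\mathsf z$. For a point sensor, $F=\partial_1\partial_2\Psi$ is therefore real-analytic on the connected set $\mathbb T^2\setminus\{x_0\}$, and on a punctured neighborhood of $x_0$,

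$$F=\operatorname{Re}(c_0\,\mathsf z^{-3})+\text{a real-analytic function},\qquad c_0\ne0.\tag{3.3}$$

In particular, $F$ vanishes on no nonempty open set.

**Proposition 3.8 (No Invisible Ideals).** *Let $\mathcal J\ne\{0\}$ be a subspace of $H^\infty$ with $a\star\mathcal J\subset\mathcal J$ for all $a\in\mathcal T$. Then no sensor vanishes on $\mathcal J$.*

*Proof.* Let $U$ be the set of points at which some element of $\mathcal J$ is nonzero. It is open and nonempty.

Suppose that a sensor with distribution $\Psi$ vanishes on $\mathcal J$, and let $w\in\mathcal J$. The sensor then vanishes on $\psi_{p-Lm}\star(\psi_{Lm}\star w)$. Sum Lemma 3.7 over the rapidly decaying Fourier coefficients of $w$ and let $L\to\infty$. This gives $\langle T_m\Psi,\,e^{ip\cdot x}\,m\cdot w\rangle=0$ for all $p$, that is,

$$(m\cdot w)\,T_m\Psi=0\quad\text{as a distribution}.$$

If $w(x)\ne0$, then $m\cdot w(x)\ne0$ for some $m\in\{(1,0),(0,1)\}$ and for some $m\in\{(1,1),(1,-1)\}$. The corresponding operators $T_m$ are $\pm\partial_1\partial_2$ and $\pm(\partial_1^2-\partial_2^2)$. Thus every sensor that vanishes on $\mathcal J$ satisfies

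$$\partial_1\partial_2\Psi=(\partial_1^2-\partial_2^2)\Psi=0\quad\text{on }U.\tag{3.4}$$

If some $x_0$ lay outside $U$, a point sensor at $x_0$ would vanish on $\mathcal J$, and (3.4) would contradict (3.3). Hence $U=\mathbb T^2$. Now (3.4) forces the Fourier coefficients of $\Psi$ to vanish unless $k_1k_2=k_1^2-k_2^2=0$. So $\Psi=0$, a contradiction. ∎

### 3.2. Proof of Theorem 3.4

Let $\mathcal P$ be the linear span of the functions of $(t,v_1,v_2,w)$ of the form $\Lambda(x_1,\dots,x_j)$. Here $\Lambda$ is a continuous multilinear form on $H^\infty$, and each $x_i$ is one of $v_1,v_2,w$ or a time derivative of $f_0(t)$ of order at least zero.

For $a\in H^\infty$, let $D_a$ denote differentiation in the direction $(a,a,0)$. Let $X$ be $\partial_t$ plus differentiation along the vector field

$$\Big(f_0-\nu Av_1-\tfrac12v_1\star v_1,\ \ f_0-\nu Av_2-\tfrac12v_2\star v_2,\ \ -\nu Aw-\tfrac12(v_1+v_2)\star w\Big).$$

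Both operators preserve $\mathcal P$. Differentiating the vector field gives

$$[D_b,[D_a,X]]=-D_{a\star b},\qquad D_aX\,\lambda(w)=-\lambda(a\star w)\tag{3.5}$$

for every continuous linear functional $\lambda$. Along a triple for $f_0+\xi\cdot g$, every $\phi\in\mathcal P$ satisfies

$$\tfrac d{dt}\phi=X\phi+\sum_i\xi_i\,D_{g_i}\phi.\tag{3.6}$$

Since $\xi\in C^r$, induction shows that every element of $\mathcal P$ is $C^{r+1}$ along the triple.

Fix a triple with $\ell(w)=0$ on $I$. Let $\mathcal I$ be the subspace of functions in $\mathcal P$ that vanish along it on $I$.

*Step 1: $X$ and the $D_{g_i}$ preserve $\mathcal I$.* Let $\phi\in\mathcal I$, and let $h_0$ and $h=(h_1,\dots,h_4)$ be the values of $X\phi$ and $D_{g_i}\phi$ along the triple. By (3.6), $h_0+h\cdot\xi=0$. Differentiating $r$ times shows that $h\cdot\xi^{(r)}$ is $C^1$, because all the other terms in the Leibniz formula are.

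Fix $t$. The function $t'\mapsto(h(t')-h(t))\cdot\xi^{(r)}(t')$ is differentiable at $t$, since its first factor is differentiable and vanishes there and its second is continuous. Hence $t'\mapsto h(t)\cdot\xi^{(r)}(t')$ is differentiable at $t$. By Definition 3.2, each $h_i$ vanishes on a dense set. Thus $h=0$, and then $h_0=0$.

*Step 2: $D_a$ preserves $\mathcal I$ for all $a\in\mathcal T$.* The set of $a$ with $D_a\mathcal I\subset\mathcal I$ is a subspace containing the $g_i$. By Step 1 and the first identity in (3.5), it is closed under $\star$. Apply Lemma 3.6.

*Step 3: Conclusion.* We have $\ell(w)\in\mathcal I$. Repeated use of the second identity in (3.5) shows that, for $t\in I$, the field $w(t)$ belongs to

$$\mathcal J=\big\{y\in H^\infty:\ \ell\big(a_1\star(a_2\star\cdots(a_j\star y))\big)=0\ \text{ for all }j\ge0\text{ and }a_1,\dots,a_j\in\mathcal T\big\}.$$

This subspace is invariant under multiplication by $\mathcal T$, and $\ell$ vanishes on it. Proposition 3.8 gives $\mathcal J=\{0\}$, so the forcing is identifying.

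Finally, if two initial conditions produce the same signal on $I$, their solutions agree on $I$. By part 4 of Proposition 2.3, started at a small time $\delta>0$, they agree at time $\delta$. Let $\delta\to0$. ∎

**Remark 3.9 (White-in-Time Forcing).** Injectivity also holds almost surely for the forcing $f_0+\dot W\cdot g$, the stochastic model of [11]. Here $v_i=\tilde v_i+W\cdot g$ with $\tilde v_i\in C^1(I;H^\infty)$, and only Step 1 changes.

For $\phi\in\mathcal I$, Taylor's formula and the $\frac13$-Hölder continuity of $W$ give $h(t)\cdot(W(t')-W(t))=O(|t'-t|^{2/3})$. So $h=0$ by (3.1). Iterating, all derivatives of $\phi$ in the directions $g_i$ lie in $\mathcal I$. As $\phi$ is a polynomial, it vanishes at

$$\big(t',\ \tilde v_1(t')+W(t)\cdot g,\ \tilde v_2(t')+W(t)\cdot g,\ w(t')\big)$$

for all $t,t'\in I$. Differentiating in $t'$ at $t'=t$ gives $X\phi\in\mathcal I$.

### 3.3. Proof of Theorem 3.5

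Let $t_0<t_1$ be rational and let $R\in\mathbb N$. Let $\mathcal N(t_0,t_1,R)$ be the set of $f\in C([t_0,t_1];H^\infty)$ for which there are a triple on $(t_0,t_1]$ and a sensor $\ell$ such that

$$\sup_t\max\{\|v_1\|,\|v_2\|,\|w\|\}\le R,\qquad\|w(t_1)\|\ge1,$$

$$\|\ell\|_{-R}\le R,\qquad\max_{j\le R}|\ell(\varphi_j)|\ge1,\qquad \ell(w)\equiv0.$$

This set is closed, by Lemma 2.4 and the weak compactness of balls in $H^{-R}$. Rescaling $w$ and $\ell$ shows that a forcing in $\mathbb F$ is identifying exactly when its restrictions avoid all of these countably many sets. The identifying forcings therefore form a $G_\delta$ set.

Fix $f_0$ and one such set $\mathcal N$. By Baire's theorem, it suffices to show that the smooth periodic $\xi$ with $f_0+\xi\cdot g\notin\mathcal N$ are dense. Every neighborhood of a smooth $\xi^0$ contains all smooth periodic functions in some open $C^r$ ball around $\xi^0$. By Example 3.3(a), this ball contains an exciting periodic $\xi\in C^r$, and Theorem 3.4 gives $f_0+\xi\cdot g\notin\mathcal N$. The mollifications of $\xi$ converge to it in $C^r$. Since $\mathcal N$ is closed, they eventually lie in the ball and give forcings outside $\mathcal N$. ∎

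## 4. Stability Estimates

This section gives two quantitative forms of identifiability. The first is linear in the data and suited to long times. The second holds on an arbitrarily short window.

### 4.1. One Determining Sensor Under Periodic Forcing

For $f\in\mathbb F$, let $\mathcal K_f=\mathcal K_R$ with $R=1+\nu^{-1}\sup_t\|f(t)\|_1$. By Proposition 2.3, this ball is forward invariant and every solution enters it.

**Theorem 4.1 (Detectability for an Open and Dense Set of Forcings).** *Fix a sensor $\ell$, $\theta>0$, and $\alpha\ge0$. There is an open and dense set $\mathbb O\subset\mathbb F$, containing all identifying forcings, with the following property. For each $f\in\mathbb O$ there are $J\in\mathbb N$ and $C_*>0$ such that the difference $w$ of any two solutions starting in $\mathcal K_f$ satisfies*

$$\|w(T)\|_\alpha\le\theta\,\|w(0)\|+C_*\max_{1\le j\le J}\big|\ell\big(w(jT/J)\big)\big|.\tag{4.1}$$

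*For every $f_0\in\mathbb F$, there are trigonometric polynomials $\xi$, arbitrarily small in $C^\infty$, with $f_0+\xi\cdot g\in\mathbb O$.*

*Proof.* Let $f$ be identifying. We claim that, for some $J$, inequality (4.1) holds with $C_*=J$ for all forcings within distance $1/J$ of $f$, in a fixed metric for $\mathbb F$.

Otherwise there are forcings $f_J\to f$ and differences $w_J$ that violate it. Normalize $w_J$ by $\|w_J(T)\|_\alpha=1$, which preserves (2.2). Then

$$\|w_J(0)\|<1/\theta,\qquad\max_j|\ell(w_J(jT/J))|<1/J.$$

The corresponding triples are bounded in $H$, by Proposition 2.3. Lemma 2.4 yields a limiting triple for $f$ on $(0,T]$ with $\|w(T)\|_\alpha=1$. The sampling times become dense and the convergence is locally uniform, so $\ell(w)=0$ on $(0,T]$. This contradicts Definition 3.1.

Let $\mathbb O$ be the union of the resulting open neighborhoods. By Theorem 3.5 it is dense, and the set of smooth periodic $\xi$ with $f_0+\xi\cdot g\in\mathbb O$ is open and dense. The latter set therefore contains arbitrarily small trigonometric polynomials. ∎

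**Corollary 4.2 (One Node, Mode, or Volume Element Is Determining).** *Let $\theta<1$ and $f\in\mathbb O$, and let $v_1,v_2$ be any two solutions. If $\ell\big((v_1-v_2)(jT/J)\big)\to0$ as $j\to\infty$, then $\|v_1(t)-v_2(t)\|\to0$. If the readings agree exactly, then $\|v_1(t)-v_2(t)\|=O(\theta^{t/T})$.*

*Proof.* Once both solutions are in $\mathcal K_f$, iterate (4.1) over successive periods. Part 2 of Proposition 2.3 controls the intermediate times. ∎

### 4.2. Hölder Stability Under Random Forcing

Let $W_j$ be independent Brownian motions and let $f_0\in C^\infty([0,T];H^\infty)$. Consider

$$f=f_0+\zeta,\qquad\zeta(t)=\sigma\sum_{j\ge1}\lambda_j^{-\kappa/2}\,W_j(t)\,\varphi_j,\qquad\sigma>0,\quad\kappa>10.\tag{4.2}$$

Thus $\zeta$ is a Wiener process with Matérn-type covariance $\sigma^2A^{-\kappa}$. Its realization is regarded as known.

**Theorem 4.3 (Hölder Stability).** *Let $\ell$ be a point sensor. There is $c>0$, depending only on $\kappa$ and $\ell$, such that the following holds for almost every forcing (4.2). For every compact interval $I\subset(0,T]$ and every $R>0$, there is $C$ such that*

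$$\sup_{t\in I}\|v(t;u_1)-v(t;u_2)\|\le C\,\sup_{t\in I}\big|\ell\big(v(t;u_1)-v(t;u_2)\big)\big|^{c}\qquad\text{whenever }\|u_1\|,\|u_2\|\le R.$$

Appendix A contains the proof. The exponent does not depend on the viscosity.

## 5. Convergence of Posteriors and MAP Estimators Under Mesh Refinement

We now apply these results to the discretized Bayesian problem. Subsection 5.1 concerns the initial condition and Subsection 5.2 the current state. Throughout, the observation errors $\eta$ are independent standard Gaussians and $\gamma>0$ is the noise level.

### 5.1. Recovery of the Initial Condition

Fix $I=[t_0,t_0+\tau]\subset(0,T]$, $\alpha>2$, and $R>0$. Let the truth be $u^\dagger\in H^\alpha$, with $\|u^\dagger\|_1<R$. Write $G_u(t)=\ell(v(t;u))$ and $G^n_u(t)=\ell(v^n(t;u))$. The data are

$$y_i=G_{u^\dagger}(t_i)+\gamma\eta_i,\qquad t_i=t_0+i\tau/N,\quad 1\le i\le N.$$

The prior is the Gaussian measure on $\mathcal V_n$ with mean zero and covariance $A^{-\alpha}$, conditioned on $\mathcal K_R$. The posterior $\mu^{n,N}$ has density proportional to $e^{-\Phi}$ with respect to the prior, where

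$$\Phi(u)=\frac1{2\gamma^2}\sum_{i=1}^N|y_i-G^n_u(t_i)|^2.$$

A MAP estimator $\hat u^{n,N}$ is a minimizer of $\Phi(u)+\frac12\|u\|_\alpha^2$ over $\mathcal K_R\cap\mathcal V_n$.

**Theorem 5.1 (Convergence to the True Flow).** *Let $n,N\to\infty$, with no relation between them.*

1. *Let $f$ be identifying and let $\ell$ be any sensor. Then $\hat u^{n,N}\to u^\dagger$ in $H$ and $\mu^{n,N}(\|u-u^\dagger\|>\epsilon)\to0$ for every $\epsilon>0$, both in probability.*
2. *Let $\ell$ be a point sensor. For almost every forcing (4.2) there are $c,C>0$ such that the set of $u$ satisfying*
$$\sup_{t\in I}\|v(t;u)-v(t;u^\dagger)\|\le C(n\wedge N)^{-c},\qquad\|u-u^\dagger\|\le\frac{C}{\sqrt{\log(n\wedge N)}}$$
*contains $\hat u^{n,N}$ with probability tending to one, and its posterior mass tends to one in probability.*

The logarithmic rate in part 2 is the one obtained in [21] from measurements spread over the whole domain.

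*Proof.* Let $\rho(u)^2=\tau^{-1}\int_I|G_u-G_{u^\dagger}|^2\,dt$. By Proposition 2.3, the following hold uniformly on $\mathcal K_R$:

- $G_u$ and $G_u^n$ are bounded and Lipschitz on $I$;
- $\sup_I|G_u-G_u^n|\le Cn^{-1/4}$;
- $\rho$ is Lipschitz with respect to $\|\cdot\|$.

By Kolmogorov's inequality, $\max_{j\le N}|\eta_1+\dots+\eta_j|\le N^{3/4}$ with probability at least $1-N^{-1/2}$. We work on this event. Summation by parts gives

$$\frac{2\gamma^2}N\Phi(u)=\frac{\gamma^2}N\sum_i\eta_i^2+\rho(u)^2+O\big((n\wedge N)^{-1/4}\big)\tag{5.1}$$

uniformly on $\mathcal K_R$. Put $r=(n\wedge N)^{-c}$, where $c\le1/8$ is so small that $2c/(\alpha-2)\le1-2c$. Comparing $\hat u^{n,N}$ with $P_nu^\dagger$, which satisfies $\rho(P_nu^\dagger)\le Cn^{-1/2}$, gives $\rho(\hat u^{n,N})\le Cr$.

For small $r$, the ball $\{u\in\mathcal V_n:\|u-P_nu^\dagger\|_1\le r\}$ lies in $\mathcal K_R$, and $\rho\le Cr$ on it. The Cameron–Martin formula and the standard small-ball bound [19] show that its prior mass is at least

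$$e^{-\|u^\dagger\|_\alpha^2/2}\exp\big(-Cr^{-2/(\alpha-2)}\big)\ge e^{-CNr^2}.$$

Together with (5.1), this gives $\mu^{n,N}(\rho>Kr)\le e^{-Nr^2}\to0$ for a large enough constant $K$.

In part 1, $\rho$ is continuous on the compact set $\mathcal K_R\subset H$ and vanishes only at $u^\dagger$, by Theorem 3.4. The claim follows. In part 2, the Lipschitz bound in time gives $\sup_I|G_u-G_{u^\dagger}|\le C\rho(u)^{2/3}$. Apply Theorem 4.3, and then part 4 of Proposition 2.3. ∎

### 5.2. Long-Time Accuracy

Fix a sensor $\ell$ and $\alpha\ge0$. Let $f\in\mathbb O$, $J$, and $C_*$ be as in Theorem 4.1 with $\theta=1/8$. Define

$$\mathcal F(u)=\big(\ell(v(jT/J;u))\big)_{j=1}^J,$$

and let $\mathcal F^n$ be its Galerkin version. The true state at time $kT$ is $u_k=v(kT;u^\dagger)$, where $u^\dagger\in H$ is arbitrary. The data in the following period are $y_k=\mathcal F(u_k)+\gamma\eta_k\in\mathbb R^J$.

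Fix $\beta\ge4C_*$, set $\hat v_0=0$, and define, with a measurable choice of minimizer,

$$\hat u_k\in\operatorname*{arg\,min}_{u\in\mathcal K_f\cap\mathcal V_n}\Big\{\|u-\hat v_k\|_\alpha^2+\beta^2|y_k-\mathcal F^n(u)|^2\Big\},\qquad\hat v_{k+1}=v^n(T;\hat u_k).$$

Thus $\hat u_k$ is a MAP estimator for the Gaussian prior with mean $\hat v_k$ and covariance $\beta^2\gamma^2A^{-\alpha}$, conditioned on $\mathcal K_f$. The scheme is cycled 4DVar, and our argument follows the pattern used for moving-horizon estimators [22].

**Theorem 5.2 (Time-Uniform Accuracy).** *Let $k_0\ge1$ be such that $u_{k_0-1}\in\mathcal K_f$. There is $C$, independent of $n$, $\gamma$, $k$, and $u^\dagger$, such that*

$$\big(\mathbb E\|\hat v_k-u_k\|_\alpha^2\big)^{1/2}\le C\big(2^{-(k-k_0)}+\gamma+n^{-1/4}\big),\qquad k\ge k_0.$$

*If $u^\dagger$ is drawn, independently of the noise, from any prior on $H$ with finite second moment, then the filtering distribution satisfies*

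$$\limsup_{k\to\infty}\mathbb E\big\|u_k-\mathbb E[u_k\mid y_0,\dots,y_{k-1}]\big\|^2\le C\gamma^2.$$

*Proof.* Let $e_k=\|\hat v_k-u_k\|_\alpha$. Smoothing gives $e_{k_0}\le C$. Put $\delta_k=\gamma|\eta_k|+Cn^{-1/4}$, where the second term bounds the Galerkin errors in $\mathcal F$ and in the state at time $T$ over $\mathcal K_f$.

For $k\ge k_0$, comparison with the competitor $P_nu_k$ gives

$$\|\hat u_k-\hat v_k\|_\alpha\le e_k+\beta\delta_k,\qquad|y_k-\mathcal F^n(\hat u_k)|\le e_k/\beta+\delta_k.$$

Hence $\|\hat u_k-u_k\|\le2e_k+\beta\delta_k$ and $|\mathcal F(\hat u_k)-\mathcal F(u_k)|\le e_k/\beta+3\delta_k$. By (4.1),

$$e_{k+1}\le\tfrac18(2e_k+\beta\delta_k)+C_*(e_k/\beta+3\delta_k)+\delta_k\le\tfrac12e_k+C\delta_k.$$

Iteration and Minkowski's inequality prove the first claim.

For the second, we use as in [24] that the conditional mean has smaller mean-square error than $\hat v_k$. Since $\|\hat v_k-u_k\|\le\|u^\dagger\|+C$, the reverse Fatou lemma bounds the limit superior by $C(\gamma+n^{-1/4})^2$. Let $n\to\infty$. ∎

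## 6. Conclusion and Future Directions

Under generic time-dependent forcing, a single sensor identifies a two-dimensional Navier–Stokes flow at any viscosity, and discretized Bayesian estimators built from it converge to that flow.

Three questions remain. The first is whether a fixed number of sensors suffices for generic steady forcing; our method needs time dependence. The second is how $J$ and $C_*$ grow with the Grashof number, which decides when a small sensor network is useful in practice. The third is computational: the estimators of Section 5 are global minimizers of nonconvex functionals, and we have not bounded the cost of finding them.

## Appendix A. Proof of Theorem 4.3

Since $\kappa>10$, almost surely $\zeta\in C^{1/3}([0,T];H^9)$. We first quantify Step 1 of Subsection 3.2.

**Lemma A.1 (Quantitative Separation).** *Almost surely, the following holds for every compact interval $I\subset[0,T]$ and every $K>0$. Let $h_0:I\to\mathbb R$ and $h:I\to H^{-5}$ be bounded by $K$ and $K$-Lipschitz. If $\dot\phi=h_0+\langle h,\zeta\rangle$ and $|\phi|\le\epsilon$ on $I$, then*

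$$\sup_I\big(|h_0|+\|h\|_{-6}\big)\le C\epsilon^{1/(12(\kappa-5))},$$

*where $C$ depends only on $I$, $K$, and the forcing.*

*Proof.* We may assume that $\epsilon$ is small. The function $\dot\phi$ is $\frac13$-Hölder, so $|\dot\phi|\le2\epsilon/\delta+C\delta^{1/3}$ for small $\delta$. Taking $\delta=\epsilon^{3/4}$ gives $|\dot\phi|\le C\epsilon^{1/4}$.

For $M\in\mathbb N$, divide $[0,T]$ into $M^4$ cells of length $\tau=TM^{-4}$, and call $4M$ consecutive cells a *run*. The normalized increments of $W_1,\dots,W_M$ over a run form a $4M\times M$ standard Gaussian matrix. Its smallest singular value is at least $\sqrt M/2$, except with probability at most $e^{-M/8}$ [7, Theorem II.13]. By the Borel–Cantelli lemma, almost surely this bound holds for all runs once $M$ is large. Writing $\Delta\zeta$ for the increment over a cell, we obtain for every run and every $y\in H^{-5}$

$$\max_{\text{cells in the run}}|\langle P_My,\Delta\zeta\rangle|\ge\tfrac\sigma4\,\tau^{1/2}\,\|P_My\|_{-\kappa}.\tag{A.1}$$

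Given $t\in I$, choose a run contained in $I$ and within distance $CM^{-3}$ of $t$. For $t'$ in this run,

$$\dot\phi(t')=h_0(t)+\langle h(t),\zeta(t')\rangle+O(M^{-3}).$$

Hence $|\langle h(t),\Delta\zeta\rangle|\le C(\epsilon^{1/4}+M^{-3})$ on each of its cells. The high modes contribute

$$|\langle h(t)-P_Mh(t),\Delta\zeta\rangle|\le K\lambda_M^{-2}\|\Delta\zeta\|_9\le CM^{-2}\tau^{1/3}\le CM^{-3}.$$

Combining these bounds with (A.1) and $\|h-P_Mh\|_{-\kappa}\le C/M$, we find

$$\|h(t)\|_{-\kappa}\le C\big(M^2\epsilon^{1/4}+M^{-1}\big).$$

Take $M=\lceil\epsilon^{-1/12}\rceil$ and interpolate between $H^{-\kappa}$ and $H^{-5}$ to bound $\|h\|_{-6}$. Finally, $|h_0|\le|\dot\phi|+\|h\|_{-6}\|\zeta\|_6$. ∎

*Proof of Theorem 4.3.* Let $v_i=v(\cdot\,;u_i)$, $w=v_1-v_2$, and $\epsilon=\sup_I|\ell(w)|$. By Proposition 2.3, the fields $v_1,v_2,w$ are bounded in $H^9$ and Lipschitz in $H^7$ on $I$, uniformly in $u_1,u_2$. We may therefore assume that $\epsilon$ is small.

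*Step 1: Two multiplications.* Let $X$ and $D_a$ be as in Subsection 3.2. For $\|a\|_6\le1$, consider

$$\phi_0=\ell(w),\qquad\phi_1=X\phi_0,\qquad\phi_2=\ell(a\star w),\qquad\phi_3=X\phi_2.$$

Since $\ell\in H^{-2}$, each $\phi_j$ is a sum of multilinear forms bounded on $H^5$. Each $X\phi_j$ is then a sum of forms bounded on $H^7$. The bounds are uniform in $a$. Along the solutions, $\dot\phi_j=X\phi_j+D_{\zeta(t)}\phi_j$. So Lemma A.1 applies with $h_0=X\phi_j$ and $\langle h,b\rangle=D_b\phi_j$.

By (3.5), $D_a\phi_1=-\phi_2$ and $D_b\phi_3=-\ell(a\star(b\star w))$. Applying the lemma to $\phi_0,\phi_1,\phi_2,\phi_3$ in turn gives, for $t\in I$,

$$\big|\ell\big(a\star(b\star w(t))\big)\big|\le C\epsilon^{c}\,\|a\|_6\,\|b\|_6.\tag{A.2}$$

*Step 2: A weighted bound.* Let $F=\partial_1\partial_2\Psi$ as in (3.3), and fix $m\in\{(1,0),(0,1)\}$. Use (A.2) with $a=\psi_{p-Lm}$ and $b=\psi_{Lm}$, noting that $\|\psi_k\|_6\le C|k|^5$. Lemma 3.7 and the bound on $\|w\|_9$ give

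$$\big|\langle F,\,e^{ip\cdot x}\,m\cdot w\rangle\big|\le C(1+|p|)^5\big(\epsilon^cL^{11}+L^{-1}\big),\qquad p\in\mathbb Z^2.$$

Optimizing over $L$ and decreasing $c$ yields $\|Fw\|_{H^{-7}(\mathbb T^2)}\le C\epsilon^c$.

Let $\chi(x)=\big(2-\cos(x_1-x_{0,1})-\cos(x_2-x_{0,2})\big)^3$. This smooth function vanishes only at $x_0$, and $\chi\asymp|x-x_0|^6$ there. Since $F$ is a third derivative of $G$, the distribution $\chi F$ is a $C^1$ function. Thus $\chi Fw$ is bounded in $H^1(\mathbb T^2)$ and is $O(\epsilon^c)$ in $H^{-7}(\mathbb T^2)$. Interpolation gives, with a smaller $c$,

$$\|\chi Fw\|_{L^2}\le C\epsilon^c.$$

*Step 3: Removing the weight.* A real-analytic function that vanishes on no open set has, on compact sets, sublevel sets $\{|\cdot|<\delta\}$ of measure at most $C\delta^{c'}$ for some $c'>0$. This is a standard consequence of the Weierstrass preparation theorem. Apply it to $F$ away from $x_0$, and to $|x-x_0|^6F$ near $x_0$, which is real-analytic by (3.3). We obtain $|\{|\chi F|<\delta\}|\le C\delta^{c'}$, with $c'$ depending only on $\ell$. Therefore, for $t\in I$,

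$$\|w(t)\|^2\le\delta^{-2}\|\chi Fw(t)\|_{L^2}^2+C\delta^{c'}\|w(t)\|_{L^\infty}^2\le C\big(\delta^{-2}\epsilon^{2c}+\delta^{c'}\big).$$

Choosing $\delta=\epsilon^{c/2}$ completes the proof. ∎
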